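\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{weakfactor}{Weak Factorization Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\C}{\operatorname C}
\newcommand{\T}{\mathsf T}
\newcommand{\BMO}{\textup{BMO}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}

\begin{document}
\title{Rigidity of Multiparameter Commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In one parameter, all nontrivial smooth homogeneous singular integrals have bounded commutators with the same symbols. We show that in three or more parameters the opposite extreme holds. The iterated commutators of one system control those of another on $L^2$ if and only if, in each variable, the second multiplier is an operator Lipschitz function of the first. The proof rests on a transference principle, by which two additional parameters turn scalar symbols into matrix symbols of arbitrary size. In two or more parameters, and on every $L^p$, we also determine the systems that are equivalent to the Riesz transforms.
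\end{abstract}

\maketitle

\section{Introduction}

With a single parameter, the boundedness of a commutator does not depend on the singular integral used to form it. Coifman, Rochberg and Weiss \cite{CRW} identified the symbols of bounded Riesz commutators as $\BMO$. Janson \cite{Jan} and Uchiyama \cite{Uch} showed that any one nonconstant smooth homogeneous multiplier gives the same class.

Ferguson and Lacey \cite{FL}, Lacey, Petermichl, Pipher and Wick \cite{LPPW}, and Dalenc and Petermichl \cite{DP} sought the same picture on product spaces, with the product $\BMO$ of Chang and Fefferman \cite{CF1} as the common class. The upper bound of \cite{LPPW} stands. The lower bounds use an estimate refuted by Holmes, Treil and Volberg \cite[\S10]{HTV}. Very recently, Limani, Perfekt and Rydhe \cite{LPR} and Ma, Lu and Zu \cite{MLZ} proved that for Hilbert transforms the conclusion is false as well; see also \cite{S1,S2}. This leaves the underlying question open. Is there a common class of symbols at all, and if not, when do the commutators of one family of operators control those of another? That question is the subject of this paper.

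A \emph{multiplier} on $\R^d$ will be a function that is smooth away from the origin and homogeneous of degree zero. A \emph{system} is a nonconstant smooth map
\[
m=(m^1,\dots,m^k):S^{d-1}\longrightarrow\R^k
\]
each of whose components is even or odd. Every finite dimensional space of multipliers closed under conjugation and reflection has a basis of such components. The Riesz transforms correspond to $m(\xi)=\xi$. Given systems $\vec m=(m_1,\dots,m_t)$ on $\R^{d_1},\dots,\R^{d_t}$, and a Schwartz function $b$ on the product, set
\begin{gather*}
\C_{\vec\jmath}(b)\eqdef[m_1^{j_1}(D_1),\cdots[m_t^{j_t}(D_t),\operatorname M_b]\cdots],\\
\norm b_{\vec m,p}\eqdef\max_{\vec\jmath}\,\norm{\C_{\vec\jmath}(b)}_{p\to p}.
\end{gather*}
Here $\operatorname M_b$ is multiplication by $b$. We ask for which $\vec m$ and $\vec n$ one has
\begin{equation}\label{e.compare}
\norm b_{\vec n,p}\lesssim\norm b_{\vec m,p}\qquad\text{for all Schwartz functions }b.
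\end{equation}

Say that a system $n$ is an \emph{operator Lipschitz function} of a system $m$ if there is a constant $C$ such that
\begin{equation}\label{e.OL}
\max_j\bigl\lVert\bigl((n^j(\xi_\alpha)-n^j(\xi_\beta))A_{\alpha\beta}\bigr)\bigr\rVert
\le C\max_j\bigl\lVert\bigl((m^j(\xi_\alpha)-m^j(\xi_\beta))A_{\alpha\beta}\bigr)\bigr\rVert
\end{equation}
for all $r$, all points $\xi_1,\dots,\xi_r$ of the sphere, repetitions allowed, and all $r\times r$ matrices $A$. The norms are operator norms. This says that $n=\varphi\circ m$, with $\varphi$ operator Lipschitz on the image of $m$ in the sense of perturbation theory \cite{AP}.

\begin{maintheorem}
Let $t\ge3$ and $p=2$. The inequality \eqref{e.compare} holds if and only if $n_s$ is an operator Lipschitz function of $m_s$ for every $1\le s\le t$.
\end{maintheorem}

Thus an inequality between iterated commutators holds for multiplication operators only when it holds with an arbitrary bounded operator in place of $\operatorname M_b$. In particular, the commutator norm determines the level sets of every $m_s$. Smooth functions $\varphi$ are operator Lipschitz, but Lipschitz functions need not be. By a theorem of Kato \cite{Kato}, \eqref{e.OL} fails for the systems $m(\xi)=\operatorname{sign}(\xi_1)\exp(-\xi_1^{-2})$ and $n=\abs m$ when $d\ge2$.

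For the comparison with the Riesz transforms, we obtain a complete answer in two parameters as well, and for every $p$.

\begin{theorem}\label{t.riesz}
Let $t\ge2$ and $1<p<\infty$. Then $\norm b_{\vec m,p}\lesssim\norm b_{\textup{Riesz},p}$ for every $\vec m$. The reverse inequality holds if and only if every $m_s$ is a smooth embedding of $S^{d_s-1}$. The inequality $\norm b_{\BMO}\lesssim\norm b_{\textup{Riesz},p}$ is false for every choice of dimensions.
\end{theorem}

The embedding condition was introduced in \cite{DP} as a sufficient condition for characterizing product $\BMO$. It turns out to be necessary and sufficient for equivalence with the Riesz norm. It excludes all even systems, such as the one formed from the Beurling transform. By the Borsuk--Ulam theorem, it requires at least $d_s$ odd multipliers in the $s$th variable. We will also see that for $t=2$ not one of the $d_1d_2$ Riesz commutators is controlled by the others.

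The Main Theorem has a dual form. Define bilinear operators by
\[
\int\C_{\vec\jmath}(b)f\cdot g=\int b\,\Pi_{\vec\jmath}(f,g).
\]
Let $\mathcal W_{\vec m}\subset L^1$ consist of the sums $\sum_{\vec\jmath,k}\Pi_{\vec\jmath}(f_{\vec\jmath,k},g_{\vec\jmath,k})$ for which $\sum\norm{f_{\vec\jmath,k}}_2\norm{g_{\vec\jmath,k}}_2$ is finite, normed by the infimum of this last sum. For $t=1$ all these spaces equal $H^1$.

\begin{weakfactor}
For $t\ge3$, we have $\mathcal W_{\vec n}\subset\mathcal W_{\vec m}$ if and only if $n_s$ is an operator Lipschitz function of $m_s$ for every $s$.
\end{weakfactor}

Sufficiency in these theorems is standard functional calculus, and the work lies in necessity. We start from a version of Carleson's example \cite{Car} built on a binary tree, with the two variables scaled by opposite depth first orders, and with factors that oscillate along a diagonal. These weights come from \cite[\S2.3]{LPR} and \cite[\S2.5]{MLZ}. For analytic functions on the bidisc, a counterpart of our Lemma~\ref{l.diag} is in \cite{LPR}. We show that the Carleson embedding for these weights is large only near two directions in frequency. This lets a commutator measure the difference of a multiplier at two prescribed points, and leads to Theorem~\ref{t.riesz}.

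The Main Theorem needs a different symbol, indexed by \emph{pairs} of leaves of a tree of depth $N$. In its commutators, the mixed paraproducts have size $\log N$, while all other terms have size $O(\sqrt{\log N})$. Mixed paraproducts can be assembled like the entries of a matrix. The result is Theorem~\ref{t.transfer}, which turns a scalar inequality in $t$ parameters into an inequality in $t-2$ parameters for matrix symbols, uniformly in their size. Matrix symbols are then tested with a matrix of Hilbert type, a device familiar from the work of Nazarov, Pisier, Treil and Volberg \cite{NPTV}. We do not determine the exact condition for \eqref{e.compare} for general pairs when $t=2$ or $p\neq2$.

The tree, its embeddings and the paraproducts are treated in \S\ref{s.tree}--\S\ref{s.para}. Sufficiency is proved in \S\ref{s.upper}, Theorem~\ref{t.riesz} is completed in \S\ref{s.lower}, and the Main Theorem in \S\ref{s.transfer}.

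\section{Frequencies on a Tree}\label{s.tree}

The constructions take place on $\R^{d_1}\times\R^{d_2}$, with variables $(x,y)$ and frequencies $(\zeta,\zeta')$. Primes refer to the second variable, and statements about one variable also hold for the other. Unmarked norms are $L^2$ norms or operator norms on $L^2$. We write $\e(u)=\exp(\sqrt{-1}\,u)$, and say that $\e(\kappa\cdot x)$ has frequency $\kappa$. Fix a Schwartz function $\Phi(x,y)$ with $0\le\Phi\le1$, $\Phi(0)>0$, and spectrum in $\{\abs\zeta,\abs{\zeta'}\le1\}$.

Four integers are chosen in turn: a matrix size $r\ge1$, a depth $N\ge2$, a degree $J$, and a very large $Q$. Implied constants never depend on $N$, $J$ or $Q$. An error is \emph{negligible} if it is at most $C(r,N,J)/Q$ times a constant depending only on the multipliers involved. We take $Q$ so large that the finitely many factors $C(r,N,J)/Q$ below are less than $1/N$. This choice does not depend on the multipliers.

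Consider the binary tree with root $o$ and leaves at depth $N$. Write $u\preceq v$ if $u$ is an ancestor of $v$ or $u=v$, and write $v^-$ for the parent of $v$. The \emph{height} of a vertex is $N$ minus its depth. List the vertices depth first, each before its descendants, starting from position $0$. Let $k(v)$ be the position of $v$ when left subtrees are visited first, and $k'(v)$ its position when right subtrees are visited first. Both $k$ and $k'$ increase along paths from the root, and they put incomparable vertices in opposite orders.

The letters $i,j$ denote leaves. We write $i>j$ if $k(i)>k(j)$, and $h_{ij}$ for the height of their last common ancestor. Set
\[
R_v\eqdef Q^{5k(v)},\qquad R'_v\eqdef Q^{5k'(v)}.
\]
Let $P_v$ and $P_v'$ be the Fourier projections onto $\{\abs\zeta\le QR_v\}$ and $\{\abs{\zeta'}\le QR_v'\}$, and let $E_v\eqdef P_vP_v'$.

Let $\tau$ be the Fej\'er mean of degree $J$ of the indicator of $(-\pi/2,\pi/2)$ on the circle. Then $\tau$ is even, $0\le\tau\le1$, and its average is $\langle\tau\rangle=\frac12$. Choose $J$ so that
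\begin{equation}\label{e.tau}
\langle\tau^4\rangle\ge\tfrac12\bigl(1-\tfrac1{4N}\bigr),\qquad\langle\tau^2\cos\rangle\ge\tfrac14 .
\end{equation}
This is possible since the two averages tend to $1/2$ and $1/\pi$. Given unit vectors $\eta\in\R^{d_1}$ and $\eta'\in\R^{d_2}$, define
\[
\theta_v\eqdef R_v\,\eta\cdot x+R'_v\,\eta'\cdot y,\qquad\tau_v\eqdef\tau(\theta_v),\qquad a_v\eqdef\prod_{o\neq u\preceq v}\tau_u .
\]
The spectrum of $a_v$ lies in $\{\abs\zeta\le2JR_v,\ \abs{\zeta'}\le2JR_v'\}$.

\begin{lemma}\label{l.average}
Let $S$ be a set of vertices with $k(u)>k(v)$ for all $u\in S$. If $g\in L^2(\R^{d_1})$ has spectrum in $\{\abs\zeta\le Q^2R_v\}$, then for every $y$
\[
\int\abs g^2\prod_{u\in S}\tau_u^2\,dx\le2^{-\abs S}\int\abs g^2\,dx .
\]
\end{lemma}

\begin{proof}
Let $u$ be the last element of $S$ in the order $k$. The nonzero $x$-frequencies of $\tau_u^2$ have modulus at least $R_u$, and the rest of the integrand has spectrum in a smaller ball. So $\tau_u^2$ may be replaced by $\langle\tau^2\rangle\le\frac12$. Repeat.
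\end{proof}

For the same reason, if the $F_u$ are trigonometric polynomials of degree at most $4J$, and $q\in\{1,2,3,4\}$, then
\begin{equation}\label{e.indep}
\int\Phi^q\prod_{u\ne o}F_u(\theta_u)=\prod_{u\neq o}\langle F_u\rangle\int\Phi^q .
\end{equation}
Below a vertex of height $H$ there are $2^{H+h-2}$ pairs $i>j$ with $h_{ij}=h$. By \eqref{e.tau}, $\langle\tau^4\rangle^{N-h}\langle\tau^2\rangle^{2h}\ge2^{-N-h-1}$. Therefore
\begin{equation}\label{e.pairs}
\sum_{i>j,\ h_{ij}=h}\int\Phi^qa_i^2a_j^2\ge\frac18\int\Phi^q,\qquad1\le h\le N.
\end{equation}

\section{Carleson Embeddings}\label{s.embed}

Fix a smooth radial function $0\le\psi\le1$, equal to one on the unit ball and to zero outside its double. Set $\psi_i(\zeta)=\psi(\zeta/QR_i)$ and $\widetilde P_i=\psi_i(D_x)$. The symbols of the operators $\widetilde P_i-P_i$ have disjoint supports.

\begin{lemma}\label{l.one}
If $v$ has height $H\ge1$, then
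\[
\sum_{i\succeq v}\norm{a_iP_ig}^2+\sum_{i\succeq v}\norm{a_i\widetilde P_ig}^2\lesssim H\norm g^2 .
\]
\end{lemma}

\begin{proof}
It suffices to treat the second sum. Fix $y$. By the classical Carleson embedding theorem in the half space, we need only check that for each ball $B$ of radius $\delta$,
\[
\sum_{i\succeq v,\ QR_i\ge1/\delta}\ \int_Ba_i^2\,dx\lesssim H\abs B .
\]
Choose $G$ with spectrum in $\{\abs\zeta\le1/\delta\}$, with $\abs G\ge1$ on $B$, and with $\norm G^2\lesssim\abs B$. Let $j$ be the first leaf in the sum. If $i>j$, the last $h_{ij}$ vertices on the path to $i$ come after $j$ in the order $k$. Lemma~\ref{l.average} gives $\int a_i^2\abs G^2dx\lesssim2^{-h_{ij}}\abs B$. At most $2^{h-1}$ leaves have $h_{ij}=h$, and $h\le H$.
\end{proof}

Let $\Gamma_\pm$ be the set of $(\zeta,\zeta')$ such that $\zeta/\abs\zeta$ is within $1/Q$ of $\pm\eta$ and $\zeta'/\abs{\zeta'}$ is within $1/Q$ of $\pm\eta'$, with the same sign in both places. Put $\Gamma=\Gamma_+\cup\Gamma_-$.

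\begin{lemma}\label{l.diag}
For $0\le l\le N$ we have
\[
\sum_{\operatorname{depth}(w)=l}\norm{a_wE_wg}^2\lesssim
\begin{cases}\norm g^2&\text{if $\widehat g=0$ on $\Gamma$},\\ N\norm g^2&\text{for all $g$}.\end{cases}
\]
\end{lemma}

\begin{proof}
Set $g_o=E_og$ and $g_v=(E_v-E_{v^-})g$. If $v_0,\dots,v_l$ is the path from $o$ to $w$, then $E_wg=\sum_sg_{v_s}$. We claim that
\begin{equation}\label{e.orth}
\langle a_w^2g_{v_s},g_{v_q}\rangle=0\qquad\text{if $q\ge s+2$ and $\widehat g=0$ on $\Gamma$}.
\end{equation}
Suppose that a frequency $(\zeta,\zeta')$ of $g_{v_q}$ is the sum of a frequency of $g_{v_s}$ and a frequency $\sum_cn_c(R_{v_c}\eta,R'_{v_c}\eta')$ of $a_w^2$. Here the $n_c$ are integers with $\abs{n_c}\le2J$. They vanish for $c>q$, since $\abs\zeta\le QR_{v_q}$. If also $n_q=0$, then $\abs\zeta\le QR_{v_{q-1}}$ and $\abs{\zeta'}\le QR'_{v_{q-1}}$, and $\widehat g_{v_q}$ vanishes there. If $n_q\ne0$, then
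\[
\zeta=R_{v_q}\bigl(n_q\eta+O(Q^{-4})\bigr),\qquad\zeta'=R'_{v_q}\bigl(n_q\eta'+O(Q^{-4})\bigr),
\]
so $(\zeta,\zeta')\in\Gamma$. This proves \eqref{e.orth}.

Consequently $\norm{a_wE_wg}^2\le K\sum_s\norm{a_wg_{v_s}}^2$, with $K=3$ in the first case of the Lemma, and $K=N+1$ in the second by Cauchy--Schwarz. Sum over $w$, and apply Lemma~\ref{l.average} to the functions $a_vg_v$. It remains to prove, for all $g$, that
\begin{equation}\label{e.bessel}
\sum_v\norm{a_vg_v}^2\lesssim\norm g^2 .
\end{equation}

Let $\Delta_o=P_o$ and $\Delta_v=P_v-P_{v^-}$, and let $v^{(s)}$ be the $s$th ancestor of $v$, with $v^{(0)}=v$. Then
\[
g_v=\sum_{s\ge0}\Delta_v\Delta'_{v^{(s)}}g+\sum_{s\ge1}\Delta_{v^{(s)}}\Delta'_vg .
\]
By symmetry we consider only the first sum. Lemma~\ref{l.average} in the variable $y$ gives
\[
\norm{a_v\Delta_v\Delta'_{v^{(s)}}g}\le2^{-s/2}\norm{\Delta_v\Delta'_{v^{(s)}}g}.
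\]
So \eqref{e.bessel} follows from Minkowski's inequality, once we show that for fixed $s$ a frequency $(\zeta,\zeta')$ is retained by $\Delta_v\Delta'_{v^{(s)}}$ for at most two vertices $v\ne o$.

We show that all such $v$ have the same parent. Let $z$ be the first vertex in the order $k$ with $\abs\zeta\le QR_z$. Then $k(v^-)<k(z)\le k(v)$, so $v^-$ lies on the path to $z$. If $s\ge1$, then $v^{(s)}$ lies on this path too. The projections $\Delta'_u$ along a path are disjoint, so $\zeta'$ determines $v^{(s)}$, and hence $v^-$. If $s=0$, suppose that $u$ and $v$ both qualify, with $v^-$ a proper ancestor of $u^-$. Let $c$ be the child of $v^-$ with $c\preceq u^-$. Then $QR_c<\abs\zeta\le QR_v$ and $QR'_c<\abs{\zeta'}\le QR'_v$. Thus $c$ precedes its sibling $v$ in both orders, which is impossible.
\end{proof}

Let $\mathcal H$ consist of $N$ and the numbers $1,2,4,\dots$ less than $N$. It has $O(\log N)$ elements, and
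\begin{equation}\label{e.dyadic}
h_{ij}^{-q}\le2^q\sum_{H\in\mathcal H,\ H\ge h_{ij}}H^{-q},\qquad q=1,2.
\end{equation}

\begin{lemma}\label{l.pair}
We have
\[
\sum_{i>j}h_{ij}^{-2}\norm{a_ia_jP_iP'_jg}^2\lesssim
\begin{cases}\log N\,\norm g^2&\text{if $\widehat g=0$ on $\Gamma$},\\ N\norm g^2&\text{for all $g$}.\end{cases}
\]
\end{lemma}

\begin{proof}
For a vertex $w$ of height $H$, let $X_w(g)$ be the sum of $\norm{a_ia_jP_iP_j'g}^2$ over the pairs $i>j$ below $w$. We first show that
\begin{equation}\label{e.Xw}
X_w(g)\lesssim H^2\norm g^2 .
\end{equation}
Write $P_i=\widetilde P_i+(P_i-\widetilde P_i)$. For the second part, drop $a_i$, sum in $j$ by Lemma~\ref{l.one} in the variable $y$, and sum in $i$ by orthogonality. This gives $O(H)\norm g^2$. For the first part, note that $\norm{[a_j,\widetilde P_i]}\lesssim\norm{\nabla_xa_j}_\infty/QR_i$ is negligible when $i>j$. Two applications of Lemma~\ref{l.one} then give
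\[
\sum_j\sum_i\norm{a_i\widetilde P_i(a_jP'_jg)}^2\lesssim H\sum_j\norm{a_jP'_jg}^2\lesssim H^2\norm g^2,
\]
and \eqref{e.Xw} follows.

The low frequencies obey a better bound. The paths to $i$ and $j$ together contain $H+h_{ij}$ vertices strictly below $w$. By Lemma~\ref{l.average},
\[
X_w(E_wg)\le\sum_{h=1}^H2^{H+h-2}\,2^{-H-h}\norm{a_wE_wg}^2\le H\norm{a_wE_wg}^2 .
\]
Let $g^w$ be the projection of $g$ onto the frequencies retained by some $P_iP'_j$ with $i,j\succeq w$, but not by $E_w$. For such a frequency, either $QR_w<\abs\zeta\le\max_{i\succeq w}QR_i$, or the same holds with primes. These intervals are disjoint for distinct $w$ of height $H$, so $\sum_w\norm{g^w}^2\le2\norm g^2$. Since $X_w(g)\le2X_w(E_wg)+2X_w(g^w)$, we obtain
\[
H^{-2}\sum_wX_w(g)\lesssim H^{-1}\sum_w\norm{a_wE_wg}^2+\norm g^2,
\]
where $w$ runs over the vertices of height $H$. Apply Lemma~\ref{l.diag}, sum over $H\in\mathcal H$, and use \eqref{e.dyadic}.
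\end{proof}

\section{Paraproducts}\label{s.para}

Call an array of Schwartz functions $(w_{ij})$, indexed by pairs of leaves, \emph{admissible} if the following conditions hold. We have $\abs{w_{ij}}\le1$, the spectrum of $w_{ij}$ lies in $\{\abs\zeta\le4JR_i,\ \abs{\zeta'}\le4JR'_j\}$, the norms $\norm{\widehat w_{ij}}_1$ are bounded independently of $Q$, and
\begin{equation}\label{e.rowcol}
\sup_j\sum_i\norm{w_{ij}P_ig}^2+\sup_i\sum_j\norm{w_{ij}P'_jg}^2\lesssim\norm g^2 .
\end{equation}
Fix unit vectors $\xi\in\R^{d_1}$ and $\xi'\in\R^{d_2}$. For $1\le\alpha,\beta\le r$ put
\[
c_{i\alpha}\eqdef\e(\alpha Q^2R_i\,\xi\cdot x),\qquad c'_{j\beta}\eqdef\e(\beta Q^2R'_j\,\xi'\cdot y).
\]
With $\alpha,\beta$ fixed, let $b_{ij}=w_{ij}c_{i\alpha}c'_{j\beta}$. We define a symbol, a paraproduct and a mixed paraproduct by
\begin{equation}\label{e.symbol}
b\eqdef\sum_{i,j}b_{ij},\qquad\Pi\eqdef\sum_{i,j}b_{ij}P_iP'_j,\qquad\Xi\eqdef\sum_{i,j}P'_jb_{ij}P_i .
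\end{equation}
The summands of $\Pi g$ have disjoint spectra, so that
\begin{equation}\label{e.Pi}
\norm{\Pi g}^2=\sum_{i,j}\norm{w_{ij}P_iP'_jg}^2 .
\end{equation}
A superscript $\T$ denotes the transpose for the pairing $\int fg$.

\begin{proposition}\label{p.para}
Let $m,m'$ be multipliers on $\R^{d_1},\R^{d_2}$. Set
\[
\mu=m(\xi)-m(D_x),\qquad\nu=m(D_x)-m(-\xi),
\]
and define $\mu',\nu'$ likewise. For an admissible array,
\begin{equation}\label{e.para}
[m(D_x),[m'(D_y),\operatorname M_b]]=\Pi\mu\mu'+\nu\nu'\Pi^\T+\nu'\Xi\mu+\nu\Xi^\T\mu'+O(1)
\end{equation}
in operator norm.
\end{proposition}

\begin{proof}
Fix $i$, and write $R=R_i$ and $K=\alpha Q^2R$. For $\abs\kappa\le4JR$, the commutator of $m(D)$ with $\e((\kappa+K\xi)\cdot x)$ moves the frequency $\zeta$ to $\zeta^*=\zeta+\kappa+K\xi$, with coefficient $m(\zeta^*)-m(\zeta)$. Up to a negligible error, uniformly in $\zeta$, this coefficient equals $\lambda_i(\zeta)+\lambda_i^\sharp(\zeta^*)$, where
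\begin{align*}
\lambda_i(\zeta)&=(m(\xi)-m(\zeta))\psi_i(\zeta)\\
&\quad+(m(\zeta+K\xi)-m(\zeta))\bigl(1-\psi_i(\zeta)-\psi_i(\zeta+K\xi)\bigr)\mathbf 1_{\abs\zeta\le Q^3R},\\
\lambda^\sharp_i(\zeta)&=(m(\zeta)-m(-\xi))\psi_i(\zeta).
\end{align*}
To see this, split the coefficient by the partition of unity $\psi_i(\zeta)$, $\psi_i(\zeta^*)$, $1-\psi_i(\zeta)-\psi_i(\zeta^*)$. On the support of the first function $m(\zeta^*)=m(\xi)+O(1/Q)$. On that of the second $m(\zeta)=m(-\xi)+O(1/Q)$. In the third, replace $\psi_i(\zeta^*)$ by $\psi_i(\zeta+K\xi)$, at a cost $O(J/Q)$. The new factor vanishes unless $\abs{\zeta+K\xi}\ge QR$, and there $m(\zeta^*)=m(\zeta+K\xi)+O(J/Q)$. Finally, $m(\zeta+K\xi)-m(\zeta)=O(r/Q)$ for $\abs\zeta>Q^3R$.

Let $L_i$ and $L_i^\sharp$ be the operators with symbols $\lambda_i$ and $\lambda_i^\sharp$. Do the same in $y$, and integrate against $\widehat w_{ij}$. Up to a negligible error, the commutator is
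\begin{equation}\label{e.four}
\sum b_{ij}L_iL'_j+\sum L_i^\sharp L_j'^\sharp b_{ij}+\sum L_j'^\sharp b_{ij}L_i+\sum L_i^\sharp b_{ij}L_j' .
\end{equation}

The shells $\Omega_i=\{QR_i/2<\abs\zeta\le2Q^3R_i\}$ are disjoint, and the following facts can be read off from the supports.
\begin{enumerate}
\item[(a)] $L_i=\mu P_i+\rho_i$ and $L_i^\sharp=\nu P_i+\rho_i^\sharp$, where $\rho_i$ and $\rho_i^\sharp$ have bounded symbols supported in $\Omega_i$.
\item[(b)] The operators $b_{ij}P_i$, $b_{ij}\rho_i$ and $b_{ij}(\rho_i^\sharp)^\T$ produce only $x$-frequencies in $\Omega_i$. By transposition, $P_ib_{ij}$ and $\rho_i^\sharp b_{ij}$ annihilate the $x$-frequencies outside $\Omega_i$.
\end{enumerate}
By (a), \eqref{e.rowcol} remains true with $P_i$ replaced by $L_i$ or $(L_i^\sharp)^\T$, and similarly in $y$.

The first sum in \eqref{e.four} differs from $\Pi\mu\mu'$ by $\sum b_{ij}(\rho_iL'_j+\mu P_i\rho_j')$. By (b) the summands have orthogonal ranges. Applied to $f$, the difference therefore has squared norm at most
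\[
2\sum_i\sum_j\norm{w_{ij}L_j'\rho_if}^2+2\sum_j\sum_i\norm{w_{ij}P_i\mu\rho_j'f}^2\lesssim\norm f^2 .
\]
The second sum is handled in the same way after transposition.

The third sum differs from $\nu'\Xi\mu$ by
\[
\sum_i\Bigl(\sum_jL_j'^\sharp b_{ij}\Bigr)\rho_i+\sum_j\rho_j'^\sharp\Bigl(\sum_ib_{ij}P_i\Bigr)\mu .
\]
By (b), the first expression is an orthogonal direct sum over the shells $\Omega_i$, and the second over the shells $\Omega'_j$. Each inner sum is bounded by \eqref{e.rowcol}, since either its summands or their transposes have orthogonal ranges. The fourth sum is symmetric to the third.
\end{proof}

\section{The Upper Bound}\label{s.upper}

In this section $B$ is an arbitrary bounded operator on $L^p$ of the product space, and the systems $m,n$ act in one of the variables.

\begin{proposition}\label{p.upper}
The inequality
\[
\max_j\norm{[n^j(D),B]}_{p\to p}\lesssim\max_j\norm{[m^j(D),B]}_{p\to p}
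\]
holds for $p=2$ if $n$ is an operator Lipschitz function of $m$. It holds for all $1<p<\infty$ if $n=\varphi\circ m$ with $\varphi$ smooth and compactly supported.
\end{proposition}

\begin{proof}
Assume \eqref{e.OL}. Partition the sphere into finitely many small Borel sets, and replace $m$ and $n$ on each set by their values at one of its points. The spectral projections of these sets commute with a sequence of finite rank orthogonal projections increasing to the identity. For the compressions of $B$ to these, the inequality is \eqref{e.OL}. Pass to the strong limit, and then refine the partition.

For the second claim, Fourier inversion writes $n^j(D)$ as an integral of the operators $\e(u\cdot m(D))$ against a rapidly decreasing function of $u$. By Mikhlin's theorem their norms on $L^p$ grow at most polynomially in $u$. Now apply the identity
\[
[\e(A),B]=\sqrt{-1}\int_0^1\e(sA)\,[A,B]\,\e((1-s)A)\,ds
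\]
with $A=u\cdot m(D)$.
\end{proof}

Commutators in different variables may be taken in any order, so the Proposition can be applied one variable at a time. This proves sufficiency in the Main Theorem. If $m$ is an embedding, then every smooth function on the sphere has the form $\varphi\circ m$. As the Riesz system is an embedding, we also obtain both positive assertions of Theorem~\ref{t.riesz}.

\section{The Lower Bound}\label{s.lower}

We begin with a reduction. If \eqref{e.compare} holds, then it holds for every subcollection of the variables. Indeed, multiply the symbol by a Gaussian in each omitted variable. Its commutator with a nonconstant multiplier is nonzero, and operator norms on $L^p$ multiply under tensor products.

We use the wavelet form of the product $\BMO$ norm,
\[
\norm b_{\BMO}^2=\sup_U\,\abs U^{-1}\sum_{R\subset U}\sum_{\vec\varepsilon}\abs{\langle b,w_R^{\vec\varepsilon}\rangle}^2 .
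\]
Here $U$ is open of finite measure, $R$ is a dyadic rectangle, and the $w_R^{\vec\varepsilon}$ are the product Meyer wavelets. Two known facts are needed. The first is the upper bound of \cite[\S5]{LPPW}, proved again in \cite{DO}: for all multipliers $m,m'$,
\begin{equation}\label{e.LPPW}
\norm{[m(D_x),[m'(D_y),\operatorname M_b]]}_{q\to q}\lesssim\norm b_{\BMO},\qquad1<q<\infty .
\end{equation}
The second is $\norm b_4^2\lesssim\norm b_2\norm b_{\BMO}$, which is dual to interpolation between product $H^1$ and $L^2$ \cite{CF2}.

Fix $\xi,\eta,\xi',\eta'$, and take $r=1$. The diagonal array, with $w_{ii}=\Phi a_i$ and $w_{ij}=0$ for $i\neq j$, is admissible. Let $b_N$ be the resulting symbol \eqref{e.symbol}.

\begin{lemma}\label{l.bmo}
We have $\norm{b_N}_{\BMO}\simeq\sqrt N$.
\end{lemma}

\begin{proof}
By orthogonality and \eqref{e.indep}, $\norm{b_N}_2\lesssim1$. The Littlewood--Paley inequality in $x$ and \eqref{e.pairs} give $\norm{b_N}_4^4\gtrsim\int\Phi^4(\sum_ia_i^2)^2\gtrsim N$. This proves the lower bound.

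For the upper bound, fix $U$. If $\langle b_N,w_R^{\vec\varepsilon}\rangle\ne0$, then the sides of $R$ are comparable to $(Q^2R_i)^{-1}$ and $(Q^2R'_i)^{-1}$ for a unique leaf $i$, and only $b_{ii}$ contributes. Let $U_i$ be the union of these rectangles $R\subset U$, which have $O(1)$ shapes. At their scale the gradient of $a_i$ is negligible. By the decay of the wavelets, $\abs{\langle b_N,w_R^{\vec\varepsilon}\rangle}^2\lesssim\abs R(\inf_Ra_i^2+\epsilon)$ with $\epsilon$ negligible. Hence
\[
\sum_{R\subset U}\sum_{\vec\varepsilon}\abs{\langle b_N,w_R^{\vec\varepsilon}\rangle}^2\lesssim\abs U+\sum_i\int_{U_i}a_i^2 .
\]

Let $S_i$ be convolution with $\Phi(Q^2R_ix,Q^2R_i'y)$, normalized to have integral one. Then $S_i\mathbf 1_U\gtrsim1$ on $U_i$. The symbol of $S_i-E_i$ is $O(1/Q)$ on the frequencies retained by $E_i$. Elsewhere it is bounded, and vanishes unless $\zeta\in\Omega_i$ or $\zeta'\in\Omega'_i$. So $\sum_i\norm{(S_i-E_i)\mathbf 1_U}^2\lesssim\abs U$, and Lemma~\ref{l.diag} gives
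\[
\sum_i\int_{U_i}a_i^2\lesssim\abs U+\sum_i\norm{a_iE_i\mathbf 1_U}^2\lesssim N\abs U .\qedhere
\]
\end{proof}

For $\Theta=m\otimes m'$ write $\C_\Theta(b)=[m(D_x),[m'(D_y),\operatorname M_b]]$, and for signs $\sigma,\rho$ put
\[
\ell_{\sigma\rho}(\Theta)\eqdef\bigl(m(\sigma\xi)-m(\rho\eta)\bigr)\bigl(m'(\sigma\xi')-m'(\rho\eta')\bigr).
\]
Extend both definitions linearly to finite sums of tensors, and set
\[
\mathcal N_p(\Theta)\eqdef\limsup_{N\to\infty}N^{-1/2}\norm{\C_\Theta(b_N)}_{p\to p}.
\]
By \eqref{e.LPPW} and Lemma~\ref{l.bmo}, this is a finite seminorm.

\begin{proposition}\label{p.measure}
Let $1<p<\infty$. There are constants $c,K>0$, independent of $\Theta$, such that
\[
\mathcal N_p(\Theta)\le K\max_{\sigma,\rho}\abs{\ell_{\sigma\rho}(\Theta)}
\]
for all $\Theta$, and $\mathcal N_p(m\otimes m')\ge c\,\abs{\ell_{++}(m\otimes m')}$ whenever each of $m,m'$ is even or odd.
\end{proposition}

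\begin{proof}
Suppose that all four $\ell_{\sigma\rho}(\Theta)$ vanish, and sum \eqref{e.para} over the tensors in $\Theta$. The Fourier multiplier to the right of $\Pi$ is bounded, and is $O(1/Q)$ on $\Gamma$. So is the transpose of the one to the left of $\Pi^\T$. Split the input into its parts on and off $\Gamma$. By \eqref{e.Pi} and Lemma~\ref{l.diag}, these two terms are $O(1)$. Also $\norm\Xi\le1$, because the $i$th summand of $\Xi$ maps $y$-frequencies in $\Omega'_i$ to $x$-frequencies in $\Omega_i$, and annihilates the other $y$-frequencies.

Thus $\norm{\C_\Theta(b_N)}_{2\to2}=O(1)$, while $\norm{\C_\Theta(b_N)}_{q\to q}=O(\sqrt N)$ for every $q$. Interpolation gives $\mathcal N_p(\Theta)=0$. A seminorm that vanishes on the common kernel of finitely many linear functionals is dominated by them. This is the upper bound.

For the lower bound, parity gives $\C_\Theta(b)^\T=\pm\C_\Theta(b)$. So the norms on $L^p$ and $L^{p'}$ agree, and dominate the norm on $L^2$. We test the latter on
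\[
g=\Phi\sum_{v\ne o}a_{v^-}\e(\theta_v).
\]
The term indexed by $v$ has spectrum near $(R_v\eta,R'_v\eta')$, inside $\Gamma_+$. The terms are orthogonal, so $\norm g^2\lesssim N$ by \eqref{e.indep}. None has $x$-frequencies near a point $-Q^2R_i\xi$, so $\Pi^\T g=0$. By \eqref{e.para},
\[
\C_\Theta(b_N)g=\ell_{++}(\Theta)\,\Pi g+O(\norm g).
\]

A vertex off the path to $i$ comes after $i$ in one of the two orders. Hence $E_i$ retains exactly the terms with $v\preceq i$. By \eqref{e.indep} and \eqref{e.tau},
\[
\langle\Phi a_iE_ig,\Phi^2a_i\rangle=\sum_{l=1}^N\langle\tau^3\rangle^{l-1}\langle\tau^2\cos\rangle\langle\tau^2\rangle^{N-l}\int\Phi^4\gtrsim N2^{-N}.
\]
Since $\norm{\Phi^2a_i}^2\lesssim2^{-N}$, we get $\norm{\Phi a_iE_ig}^2\gtrsim N^22^{-N}$. Summing over the leaves, $\norm{\Pi g}^2\gtrsim N^2\gtrsim N\norm g^2$.
\end{proof}

\begin{theorem}\label{t.two}
Suppose that \eqref{e.compare} holds with $t=2$ and some $1<p<\infty$. Then, uniformly in the unit vectors $\xi,\eta,\xi',\eta'$,
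\begin{multline*}
\abs{n_1(\xi)-n_1(\eta)}\,\abs{n_2(\xi')-n_2(\eta')}\\
\lesssim\max_{\rho=\pm}\ \abs{m_1(\xi)-m_1(\rho\eta)}\,\abs{m_2(\xi')-m_2(\rho\eta')}.
\end{multline*}
In particular, if $n_2$ is not even, then $n_1$ is a Lipschitz function of $m_1$.
\end{theorem}

\begin{proof}
For fixed directions, apply \eqref{e.compare} to $b_N$ and use Proposition~\ref{p.measure}. By parity, $\abs{\ell_{-,\rho}}=\abs{\ell_{+,-\rho}}$ on the tensors involved.

To see uniformity, note that \eqref{e.compare} is preserved, with its constant, when $m_1$ and $n_1$ are composed with the same invertible linear map. This only conjugates the operators by a linear change of variables. The pair $(\xi,\eta)$ is the image under such a map of one of the three pairs $(e_1,e_1)$, $(e_1,-e_1)$, $(e_1,e_2)$. The same applies in the second variable, so at most nine configurations occur.

For the last statement, choose $\xi'$ with $n_2(\xi')\ne n_2(-\xi')$, and take $\eta'=-\xi'$. The term with $\rho=-$ then vanishes.
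\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.riesz}]
Suppose that $\norm b_{\textup{Riesz},p}\lesssim\norm b_{\vec m,p}$. Restrict to the $s$th variable and one other. Theorem~\ref{t.two} gives $\abs{\xi-\eta}\lesssim\abs{m_s(\xi)-m_s(\eta)}$. So $m_s$ is an injective immersion of the sphere, that is, an embedding.

Next take $\eta=\xi$ and $\eta'=-\xi'$. Then all four $\ell_{\sigma\rho}$ vanish identically, so $\norm{b_N}_{\textup{Riesz},p}=o(\sqrt N)$, whereas $\norm{b_N}_{\BMO}\simeq\sqrt N$. For $t>2$, multiply $b_N$ by a fixed product wavelet in the remaining variables. Both estimates persist.
\end{proof}

\begin{corollary}
Let $t=2$ and $1<p<\infty$. No Riesz commutator $\C_{(j_1,j_2)}(b)$ has its norm on $L^p$ dominated by those of the remaining $d_1d_2-1$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{p.measure} with $\xi=-\eta=e_{j_1}$ and $\xi'=-\eta'=e_{j_2}$. Then $\ell_{++}=4$ for the chosen pair, and all $\ell_{\sigma\rho}$ vanish for every other pair.
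\end{proof}

\section{The Transference Argument}\label{s.transfer}

For an $r\times r$ matrix $F$ of Schwartz functions, the commutator norms are defined as before, with the operators acting on $\mathbb C^r$-valued $L^2$.

\begin{theorem}\label{t.transfer}
Suppose that \eqref{e.compare} holds with $t\ge3$ and $p=2$. Then there is a constant $C$, independent of $r$, such that
\[
\norm F_{(n_3,\dots,n_t),2}\le C\norm F_{(m_3,\dots,m_t),2}
\]
for all $r\times r$ matrices $F$ of Schwartz functions on $\R^{d_3}\times\cdots\times\R^{d_t}$.
\end{theorem}

\subsection{The Selection of a Symbol}

Choose nonconstant components $n$ of $n_1$ and $n'$ of $n_2$, and unit vectors $\xi,\omega,\xi',\omega'$ with
\begin{equation}\label{e.gamma}
\gamma\eqdef\bigl(n(\xi)-n(\omega)\bigr)\bigl(n'(\omega')-n'(-\xi')\bigr)\neq0 .
\end{equation}
Build the weights $a_v$ with $\eta=\xi$ and $\eta'=-\xi'$. Set
\begin{gather*}
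\varepsilon_j\eqdef\e(\tfrac12QR_j\,\omega\cdot x),\qquad\varepsilon'_i\eqdef\e(\tfrac12QR'_i\,\omega'\cdot y),\\
w_{ij}\eqdef h_{ij}^{-1}\,\Phi\,a_ia_j\,\overline{\varepsilon_j}\,\varepsilon_i'\quad\text{for }i>j,
\end{gather*}
and $w_{ij}=0$ otherwise. For $i>j$ we have $R_j\le Q^{-5}R_i$ and $R'_i\le Q^{-5}R'_j$, so the spectrum of $w_{ij}$ is as required in \S\ref{s.para}. By \eqref{e.dyadic} and Lemma~\ref{l.one}, the left side of \eqref{e.rowcol} is at most a multiple of $\sum_{H\in\mathcal H}H^{-1}\norm g^2$. The array is therefore admissible.

Let $b^{\alpha\beta}$ and $\Xi_{\alpha\beta}$ be the symbol and the mixed paraproduct of \eqref{e.symbol}. For \emph{any} multipliers $m,m'$, our choice of $\eta,\eta'$ makes the symbols of $\mu\mu'$ and $(\nu\nu')^\T$ vanish at both points $\pm(\eta,\eta')$. They are thus $O(1/Q)$ on $\Gamma$. Proposition~\ref{p.para}, \eqref{e.Pi} and Lemma~\ref{l.pair} yield
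\begin{equation}\label{e.mixed}
[m(D_x),[m'(D_y),\operatorname M_{b^{\alpha\beta}}]]=\nu'\Xi_{\alpha\beta}\mu+\nu\Xi_{\alpha\beta}^\T\mu'+O(\sqrt{\log N}).
\end{equation}

\subsection{The Mixed Paraproduct}

Let $\mathcal K$ be the Hilbert space of families of $L^2$ functions indexed by the leaves. Define $G$ on $\mathcal K$ by
\[
(Gf)_i\eqdef\sum_jP'_j(w_{ij}P_if_j).
\]
Let $\widehat P_i$ be the projection onto $\{\abs\zeta\le2QR_i\}$. Define maps from $\mathcal K$ to $L^2$ by
\[
V_\alpha g\eqdef\sum_ic_{i\alpha}\widehat P_ig_i,\qquad W_\beta f\eqdef\sum_j\overline{c'_{j\beta}}\,\widehat P'_jf_j .
\]
The balls with center $\alpha Q^2R_i\xi$ and radius $2QR_i$ are disjoint. So $V_1,\dots,V_r$ are partial isometries with orthogonal ranges, and so are $W_1,\dots,W_r$. The operator $P'_jw_{ij}P_i$ is unchanged by $\widehat P_i$ on the left and by $\widehat P'_j$ on the right. Hence
\begin{equation}\label{e.factor}
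\Xi_{\alpha\beta}=V_\alpha GW_\beta^* .
\end{equation}
This is the sense in which the mixed paraproducts behave like matrix units.

\begin{lemma}\label{l.G}
We have $\norm G\lesssim\log N$. The families
\[
f_j=\Phi a_j\varepsilon_j,\qquad g_i=\Phi a_i\varepsilon_i'
\]
have norm $O(1)$ in $\mathcal K$, and satisfy $\langle Gf,g\rangle\gtrsim\log N$.
\end{lemma}

\begin{proof}
For arbitrary $f,g\in\mathcal K$, \eqref{e.dyadic} gives
\[
\abs{\langle Gf,g\rangle}\le\sum_{H\in\mathcal H}\frac2H\sum_{i>j,\ h_{ij}\le H}\norm{a_iP_if_j}\,\norm{a_jP'_jg_i}.
\]
For fixed $j$, the leaves $i$ in the inner sum lie below one vertex of height $H$, and the same holds with $i$ and $j$ interchanged. By Cauchy--Schwarz and Lemma~\ref{l.one}, the inner sum is $O(H)\norm f\norm g$. This proves the upper bound.

The two stated families are bounded in $\mathcal K$ by \eqref{e.indep}. For $i>j$ they satisfy $P_if_j=f_j$ and $P'_jg_i=g_i$. So, by \eqref{e.pairs},
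\[
\langle Gf,g\rangle=\sum_{i>j}h_{ij}^{-1}\int\Phi^3a_i^2a_j^2\gtrsim\sum_{h=1}^N\frac1h .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.transfer}]
Fix $F$, write $z=(x_3,\dots,x_t)$, and consider the scalar Schwartz function
\[
b(x,y,z)=\sum_{\alpha,\beta=1}^rb^{\alpha\beta}(x,y)F_{\alpha\beta}(z).
\]
Choose an even or odd multiplier in each variable. Let $B_{\alpha\beta}$ be the iterated commutator of $F_{\alpha\beta}$ in the variables $z$, so that the operator matrix $B=(B_{\alpha\beta})$ is the commutator of $F$. By \eqref{e.mixed}, the commutator of $b$ is
\begin{equation}\label{e.total}
\sum_{\alpha,\beta}\nu'\Xi_{\alpha\beta}\mu\otimes B_{\alpha\beta}+\sum_{\alpha,\beta}\nu\Xi^\T_{\alpha\beta}\mu'\otimes B_{\alpha\beta}+O_F(\sqrt{\log N}).
\end{equation}

By \eqref{e.factor}, $\norm{\sum\Xi_{\alpha\beta}\otimes B_{\alpha\beta}}\le\norm G\norm B$. Parity gives $B_{\alpha\beta}^\T=\pm B_{\alpha\beta}$, with a sign independent of $\alpha,\beta$. So transposition gives the same bound for $\sum\Xi^\T_{\alpha\beta}\otimes B_{\alpha\beta}$. It follows that
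\begin{equation}\label{e.above}
\norm b_{\vec m,2}\le C\log N\,\norm F_{(m_3,\dots,m_t),2}+O_F(\sqrt{\log N}),
\end{equation}
with $C$ independent of $r$ and $F$.

Now use $n,n'$ in the first two variables, and components of $n_3,\dots,n_t$ in the others. Let $(u_\beta)$ and $(v_\alpha)$ be unit vectors in $\mathbb C^r$-valued $L^2(dz)$. With $f,g$ as in Lemma~\ref{l.G}, apply \eqref{e.total} to $\sum_\beta W_\beta f\otimes u_\beta$, and pair the result with $\sum_\alpha V_\alpha g\otimes v_\alpha$. The norms of these two functions are bounded independently of $r$.

The second sum in \eqref{e.total} contributes nothing. Indeed, $\Xi^\T_{\alpha\beta}$ sees only $x$-frequencies with modulus in $\bigcup_i[\frac12Q^2R_i,Q^3R_i]$, while those of the test function have modulus in $\bigcup_j[\frac14QR_j,QR_j]$.

In the first sum, $\mu$ commutes with the $W_\beta$, and $\nu'$ commutes with the $V_\alpha$. Also $\widehat P'_jf_j=f_j$ and $\widehat P_ig_i=g_i$. By \eqref{e.factor}, this sum contributes
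\[
\langle\nu'G\mu f,g\rangle\,\langle Bu,v\rangle .
\]
The $x$-frequencies of $f_j$ have directions within $O(J/Q)$ of $\omega$, and the $y$-frequencies of $g_i$ have directions within $O(J/Q)$ of $\omega'$. So the first factor equals $\gamma\langle Gf,g\rangle$ up to a negligible error, with $\gamma$ as in \eqref{e.gamma}. Taking the supremum over $u,v$ and the components, we obtain
\begin{equation}\label{e.below}
\norm b_{\vec n,2}\ge c\log N\,\norm F_{(n_3,\dots,n_t),2}-O_F(\sqrt{\log N}),
\end{equation}
with $c>0$ independent of $r$ and $F$. Insert \eqref{e.above} and \eqref{e.below} into \eqref{e.compare}, divide by $\log N$, and let $N\to\infty$.
\end{proof}

\subsection{Matrix Symbols in One Parameter}

\begin{proposition}\label{p.matrix}
Let $m,n$ be systems on $\R^d$. Suppose that $\norm F_{n,2}\le C\norm F_{m,2}$ for square matrices $F$ of Schwartz functions of every size. Then \eqref{e.OL} holds with the same constant.
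\end{proposition}

\begin{proof}
Take a Schwartz function $\phi$ with $\phi(0)=1$ and $\widehat\phi\ge0$ supported in the unit ball. For $0<\delta\le1$, the function $\phi(\delta x)$ is an average of the characters $\e(\kappa\cdot x)$ with $\abs\kappa\le1$. It tends boundedly to $1$ as $\delta\to0$. So, for every matrix $F$ of trigonometric polynomials, the hypothesis applied to $\phi(\delta x)F$ gives
\begin{equation}\label{e.trig}
\norm F_{n,2}\le C\sup_{\abs\kappa\le1}\norm{\e(\kappa\cdot x)F}_{m,2}.
\end{equation}

Fix points $\xi_\alpha$ and a matrix $A$ as in \eqref{e.OL}. For a component $q$ of $m$ or $n$, write $A_q$ for the matrix $((q(\xi_\alpha)-q(\xi_\beta))A_{\alpha\beta})$. Let $T$ be the $L\times L$ matrix with entries $1/\abs{k-l}$ off the diagonal and $0$ on it. Testing on a constant vector shows that $\norm T\to\infty$ as $L\to\infty$. On the other hand, the rows and columns of $T$ have bounded $\ell^2$ norms. By Hilbert's inequality, each corner $\{k>k_0\ge l\}$ has norm at most $\pi$.

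With $Q$ large depending on $L$, put $\zeta_{\alpha k}=Q^k\xi_\alpha$ for $1\le k\le L$, and
\[
F_{(\alpha,k),(\beta,l)}(x)=A_{\alpha\beta}T_{kl}\,\e\bigl((\zeta_{\alpha k}-\zeta_{\beta l})\cdot x\bigr).
\]
Conjugate by the diagonal unitary with entries $\e(\zeta_{\alpha k}\cdot x)$. This shows that the norm of $[q(D),\e(\kappa\cdot x)F]$ is the essential supremum over $\zeta$ of the norm of the matrix
\begin{equation}\label{e.fiber}
\Bigl(\bigl(q(\zeta+\kappa+\zeta_{\alpha k})-q(\zeta+\zeta_{\beta l})\bigr)A_{\alpha\beta}T_{kl}\Bigr).
\end{equation}

Given $\zeta$, call $k$ \emph{high} if $Q^{k-1/2}>\abs\zeta$, and \emph{low} if $Q^{k+1/2}\le\abs\zeta$. At most one index is neither. Up to $O(Q^{-1/2})$, the value $q(\zeta+\kappa+\zeta_{\alpha k})$ is $q(\xi_\alpha)$ for high $k$, and $q(\zeta)$ for low $k$. For large $Q$ these errors change \eqref{e.fiber} by at most $1$ in norm.

After this change, the high--high block is $A_q$ tensored with a compression of $T$, and the low--low block is zero. Each of the two mixed blocks is a matrix of norm $O_A(1)$ tensored with part of a corner of $T$ or its transpose. The rows and columns of the exceptional index contribute $O_A(1)$. So \eqref{e.fiber} has norm at most $\norm{A_q}\norm T+O_A(1)$. For $\abs\zeta<1$ all indices are high, and its norm is at least $\norm{A_q}\norm T-1$. By \eqref{e.trig},
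\[
\norm T\max_j\norm{A_{n^j}}\le C\,\norm T\max_j\norm{A_{m^j}}+O_A(1).
\]
Divide by $\norm T$ and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Sufficiency was shown in \S\ref{s.upper}. Assume \eqref{e.compare}, and fix $s$. By the reduction at the start of \S\ref{s.lower}, we may keep only three variables, with the $s$th listed last. Theorem~\ref{t.transfer} supplies the hypothesis of Proposition~\ref{p.matrix} for $m_s$ and $n_s$. Hence $n_s$ is an operator Lipschitz function of $m_s$.
\end{proof}

\begin{proof}[Proof of the Weak Factorization Theorem]
Both spaces are Banach spaces continuously contained in $L^1$, so an inclusion between them is bounded, by the closed graph theorem. The norm of $h\mapsto\int bh$ on $\mathcal W_{\vec m}$ is $\norm b_{\vec m,2}$. So $\mathcal W_{\vec n}\subset\mathcal W_{\vec m}$ implies \eqref{e.compare}, and the Main Theorem applies.

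Conversely, assume the operator Lipschitz conditions. For a bounded operator $B$, let $\partial_{\vec\jmath}B$ be its iterated commutators with the components of $\vec m$, and let $\partial B$ be one such commutator for $\vec n$. Proposition~\ref{p.upper} gives $\norm{\partial B}\lesssim\max_{\vec\jmath}\norm{\partial_{\vec\jmath}B}$. Given $f,g\in L^2$, the Hahn--Banach theorem provides trace class operators $Z_{\vec\jmath}$, with trace norms $O(\norm f\norm g)$, such that
\[
\int(\partial B)f\cdot g=\sum_{\vec\jmath}\operatorname{tr}\bigl(Z_{\vec\jmath}\,\partial_{\vec\jmath}B\bigr)
\]
for all compact $B$. Both sides are weak$^*$ continuous in $B$, so the identity holds for $B=\operatorname M_b$ with $b\in L^\infty$. Expand each $Z_{\vec\jmath}$ into operators of rank one. This exhibits the corresponding generator of $\mathcal W_{\vec n}$ as an element of $\mathcal W_{\vec m}$ of norm $O(\norm f\norm g)$.
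\end{proof}

\end{document}
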